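\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\def\rr{\mathbb R}\def\ee{\mathbb E}\def\pp{\mathbb P}
\def\i{\mathrm i}\def\d{\mathrm d}\def\eps{\varepsilon}\def\del{\partial}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\q{\mathfrak q}\def\kk{\mathfrak k}\def\1{\boldsymbol 1}
\def\A{\mathcal A}\def\D{\mathcal D}\def\E{\mathcal E}\def\L{\mathcal L}
\def\N{\mathcal N}\def\T{\mathcal T}\def\HH{\mathcal H}
\def\tp{\tilde\psi}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Edge universality of one-dimensional quantum gases\\ with general $\beta>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
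\begin{document}
\maketitle

\begin{abstract}
We study the ground state of interacting spinless fermions on the line in a slowly varying trap. The pair potential $\mathsf V$ may be strong, rough, non-convex and of either sign. We assume only that $r^2\mathsf V(r)$ is bounded, stays above the Hardy threshold, and tends to $\beta(\beta-2)/2$ for some $\beta>1$. We prove that the extremal trajectories of the ground state diffusion converge to the Airy$_\beta$ line ensemble, with explicit centering and scaling. In particular, the rightmost particle has Tracy--Widom$_\beta$ fluctuations. Dyson Brownian motion at equilibrium is an exactly solvable member of this family. The main step is a Liouville theorem for the drift, which we derive from an inequality of Li--Yau type.
\end{abstract}

\section{Introduction and main results}

Fix a trap $\mathsf U:\rr\to\rr$, a pair potential $\mathsf V:(0,\infty)\to\rr$ and a large parameter $L$. For $n\ge1$ let
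\begin{equation}\label{eqn:H}
\mathsf H_n=-\sum_{i=1}^n\del_{q_i}^2+\sum_{i=1}^n\mathsf U(q_i/L)+\sum_{i<j}\mathsf V(q_i-q_j)
\end{equation}
on the chamber $\{q_1>\dots>q_n\}$, defined by closing its quadratic form on smooth functions of compact support. This is the Hamiltonian of $n$ spinless fermions. The chemical potential is included in $\mathsf U$.

\begin{ass}\label{ass}
The trap is continuous and $\liminf_{|q|\to\infty}\mathsf U(q)/|q|>0$. It has a largest zero $q_*$, at which it is differentiable with $\mathsf U'(q_*)>0$. The pair potential is measurable, and for some $\beta>1$,
\[
-\frac12<\inf_{r>0}r^2\mathsf V(r)\le\sup_{r>0}r^2\mathsf V(r)<\infty,\qquad \lim_{r\to\infty}r^2\mathsf V(r)=\frac{\beta(\beta-2)}2 .
\]
\end{ass}

The value $-1/2$ is the threshold in Hardy's inequality, and every limit above it corresponds to exactly one $\beta>1$. Let $\mathsf E_n$ be the lowest eigenvalue of $\mathsf H_n$, with $\mathsf E_0=0$. We choose the particle number $N=N(L)$ to minimize $\mathsf E_n$, or more generally so that
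\begin{equation}\label{eqn:N}
\mathsf E_N\le\min_n\mathsf E_n+o(L^{-2/3}).
\end{equation}
Let $\Psi>0$ be the normalized ground state of $\mathsf H_N$. The \emph{ground state diffusion} is the stationary process with invariant density $\Psi^2$ that solves
\begin{equation}\label{eqn:gsd}
\d q_i(t)=\sqrt2\,\d B_i(t)+2\,\del_i\log\Psi(q(t))\,\d t .
\end{equation}
By the Feynman--Kac formula, it describes $N$ non-intersecting Brownian paths weighted by their potential energy.

For example, if $\mathsf U(q)=q^2-1$ and $\mathsf V(r)=\beta(\beta-2)/(2r^2)$, then $\Psi^2$ is a Gaussian $\beta$-ensemble and \eqref{eqn:gsd} is Dyson Brownian motion (DBM) at equilibrium \cite{Cal,Sut}. Landon \cite{Lan} proved that this process has an edge scaling limit. The limit is now called the Airy$_\beta$ line ensemble. We denote it by $\A^\beta_1\ge\A^\beta_2\ge\cdots$, normalized as in \cite{HZ}. For general $\mathsf U$ and $\mathsf V$ there is no formula for $\Psi$. We prove that the limit is nevertheless the same. Define
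\begin{equation}\label{eqn:scale}
\ell:=\Big(\frac{\beta^2L}{4\,\mathsf U'(q_*)}\Big)^{1/3},\qquad x_i(t):=\frac{q_i(\ell^2t/\beta)-Lq_*}{\ell}.
\end{equation}

\begin{thm}\label{thm:mr}
Under Assumption \ref{ass} and \eqref{eqn:N}, for every $k$ the process $(x_1,\dots,x_k)$ converges in law to $(\A^\beta_1,\dots,\A^\beta_k)$ as $L\to\infty$, in the topology of uniform convergence on compact sets.
\end{thm}

At a fixed time, \cite{RRV} identifies the limit, and we obtain the following.

\begin{cor}
In the ground state $\Psi$, the points $(q_i-Lq_*)/\ell$ converge in law to the Airy$_\beta$ point process. The rightmost one converges to the Tracy--Widom$_\beta$ distribution.
\end{cor}

There is no small coupling constant here: the density inside the trap stays of order one. Even so, the interaction enters \eqref{eqn:scale} only through $\beta$. For instance, $\mathsf V$ can be $\gamma/(1+r^2)$ with any $\gamma>-1/2$, plus any bounded nonnegative function of compact support. The tail is attractive when $1<\beta<2$.

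The reason for Theorem \ref{thm:mr} is that the unknown drift becomes that of DBM near the edge. Write $\d x_i=\sqrt{2/\beta}\,\d B_i+b_i\,\d t$.

\begin{thm}\label{thm:drift}
Under the same assumptions, for fixed $i$ and $j$,
\[
\Big(b_i-\sum_{k\ne i}\frac1{x_i-x_k}\Big)-\Big(b_j-\sum_{k\ne j}\frac1{x_j-x_k}\Big)\longrightarrow0\quad\text{in probability.}
\]
\end{thm}

We do not obtain a rate of convergence, and we do not treat hard cores or the endpoint $\beta=1$.

\subsection{Relation to other work}

Landon \cite{Lan} constructed the edge limit of DBM for $\beta\ge1$, with a polynomial rate, by coupling systems of different sizes. Gorin, Xu and Zhang \cite{GXZ} constructed it for all $\beta>0$ and computed its Laplace transform. Huang and Zhang \cite{HZ} characterized it by an equation for the Stieltjes transform. They deduced universality for DBM with a general potential and for the Laguerre and Jacobi processes. Huang, Xu and Xu \cite{HXX} recently added non-equilibrium data, corners processes and discrete chains with dynamical loop equations. In all of these models the logarithmic interaction is visible in the drift or the transition kernel from the outset. For \eqref{eqn:H} it has to be derived. Our last step uses the characterization of \cite{HZ}.

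For $\mathsf V=0$ the model is determinantal, and its edge is well understood \cite{DLMS,DL}; see also \cite{DS}. Ferrari, Pr\"ahofer and Spohn \cite{FPS} predicted that the Airy process describes the border ledge of a crystal facet for general short-range step interactions. St\'ephan \cite{Ste} argued, semiclassically and numerically, that Tracy--Widom fluctuations survive in trapped interacting gases, and singled out inverse-square interactions as an exception. The relation of such gases to $\beta$-ensembles is studied in \cite{SLMS}. Theorem \ref{thm:mr} proves these predictions for the models \eqref{eqn:H} and determines the limit in the exceptional case. When $\beta\ne2$ there is no free fermion description, and the characterization of Aggarwal and Huang \cite{AH} does not apply. Our path measures are also in general neither log-concave nor monotone.

We now describe the proof. Where the potential is exactly inverse-square, the difference $w$ between the true drift and the DBM drift solves a linear equation. The operator in this equation is the one from the coupling arguments of \cite{BEY,Lan}. The equation is a form of the quantum Lax equation \cite{SS}, or of the commutation relation of Bakry and \'Emery \cite{BE}. Energy estimates bound $w$ only at a critical growth rate, so a new argument is needed to show that it is constant.

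We observe that the resolvent of the operator preserves monotone vectors and, up to a constant vector and a small error, maps $\lambda^2x$ to $\lambda x+w$. Letting $\lambda\to0$ shows that $w$ is monotone. This is an analogue of the Li--Yau inequality \cite{LY}, suggested by the positivity of the Dunkl kernel \cite{Ros}. The monotonicity of the operator is the mechanism behind comparison of gaps in DBM; see \cite{Tsai}. Comparing the equation at the top particle with its average at a large scale then forces $w$ to be constant.

Two parameters remain: the density and the position of the edge. We fix them with a virial identity and with trial states that have one particle more or less. These states are built from the limiting characteristic polynomial, the stochastic Airy function of \cite{LP}. We also use particle removal in the spirit of \cite{HH}, Davies' weights \cite{Dav}, a sum rule of the type in \cite{Puff}, and the moment argument of Bourgade, Mody and Pain \cite{BMP}.

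\subsection{Organization of the paper}
Section \ref{sec:aux} contains a priori estimates. Theorem \ref{thm:drift} is proved in Section \ref{sec:conv}. In Section \ref{sec:limit} we identify the limit and prove Theorem \ref{thm:mr}. The appendices contain the proof of the local energy estimate and the arguments concerning operator domains.

\section{Auxiliary results for the ground state}\label{sec:aux}

\subsection{Edge coordinates}
Write $x_{ij}=x_i-x_j$ and $g=\beta/2-1$. In the coordinates \eqref{eqn:scale}, the operator $\beta^{-1}\ell^2\mathsf H_n$ becomes
\[
H_n=-\beta^{-1}\Delta+\sum_iU(x_i)+\sum_{i<j}V(x_{ij}),
\]
where $U(x)=\beta^{-1}\ell^2\mathsf U(q_*+\ell x/L)$ and $V(r)=\beta^{-1}\ell^2\mathsf V(\ell r)$. Let $E$ and $\psi$ be the ground state energy and ground state of $H_N$. We use only the following properties. Constants do not depend on $L$, and $o(1)$ refers to $L\to\infty$ with other parameters fixed.
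\begin{itemize}
\item[(H1)] $-\kappa\le r^2V(r)\le C$, where $\max(0,-g)\le\kappa<1/(2\beta)$. Also $r^2V(r)\to g$ uniformly on $r\ge\delta$, for each $\delta>0$.
\item[(H2)] $U(x)\ge cx_+-Cx_-$, and $U(x)\to\beta x/4$ locally uniformly.
\item[(H3)] $H_n\ge E-o(1)$, uniformly in $n$.
\end{itemize}
By the approximation in Appendix \ref{a:dom} we may also assume the following, with no uniformity in $L$.
\begin{itemize}
\item[(H4)] $V(r)-gr^{-2}$ and $U(x)-\alpha x^2$ are bounded, for some $\alpha>0$.
\end{itemize}
For $u\in H_0^1$ of the chamber we have the Hardy inequality \cite{HHLT}
\begin{equation}\label{eqn:hardy}
\int|\nabla u|^2\ge\frac12\int\sum_{i<j}x_{ij}^{-2}u^2 .
\end{equation}
It follows by expanding $\sum_i\|\del_iu-\frac12\sum_{j\ne i}x_{ij}^{-1}u\|^2$ and using the identity
\begin{equation}\label{eqn:sq}
\sum_i\Big(\sum_{j\ne i}x_{ij}^{-1}\Big)^2=2\sum_{i<j}x_{ij}^{-2}.
\end{equation}
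Thus $H_n$ has form domain $\D_n=\{u\in H^1_0:|x|u\in L^2\}$. Let $\q$ be the form of $H_n-E$. On $\D:=\D_N$ it is nonnegative, and we set $\|u\|_\q^2=\q(u)+\|u\|^2$. An inequality such as $F\le\q+C$ is meant in the sense of forms. We often use the localization formula
\begin{equation}\label{eqn:ims}
\q(Gu)=\q(u,G^2u)+\beta^{-1}\|u\nabla G\|^2,\qquad\text{so that}\qquad\q(G\psi)=\beta^{-1}\ee|\nabla G|^2 .
\end{equation}
Here $\ee$ is expectation under $\psi^2$. The generator of $x(t)$ is $\L=\beta^{-1}\Delta+b\cdot\nabla$, with $b=\frac2\beta\nabla\log\psi$. Define
\[
m(z)=\sum_j\frac1{x_j-z},\quad\mu=\Re m(\i),\quad A_i=\frac2\beta\del_i-\sum_{j\ne i}\frac1{x_{ij}},\quad\hat A_i=A_i-\mu,\quad w_i=\frac{\hat A_i\psi}\psi .
\]
Then $b_i=\sum_{j\ne i}x_{ij}^{-1}+\mu+w_i$, and symmetrizing the double sum gives
\begin{equation}\label{eqn:Lm}
\L m=(m-\mu)m'+\Big(\frac1\beta-\frac12\Big)m''-\sum_j\frac{w_j}{(x_j-z)^2}.
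\end{equation}

\subsection{A priori estimates}
For $R\ge1$ let $n(R)$ be the number of particles in $[-R,R]$, and set
\begin{gather*}
\br x_R=(R^2+x^2)^{1/2},\qquad\Gamma_R=\sum_j\br{x_j}_R^{-2},\qquad\chi(x)=\big(1+R^{-2}(x+R)_-^2\big)^{-3/2},\qquad\chi_i=\chi(x_i),\\
\T_R=R^{5/2}+\sum_i\chi_i\br{x_i}_R+\sum_{i<j}\chi_ix_{ij}^{-2}.
\end{gather*}
The following estimate is proved in Appendix \ref{a:en}.

\begin{prop}\label{prop:en}
We have $\Gamma_R^3\le CR^{-4}\T_R$. There is an $L_0$ such that for all $L\ge L_0$, $R\ge1$, $n$ and $u\in\D_n$,
\[
c\int\Big(\sum_i\chi_i|\del_iu|^2+\T_Ru^2\Big)+\int\sum_{i<j}\chi_i\big(V(x_{ij})+\kappa x_{ij}^{-2}\big)u^2\le\q(u)+CR^{5/2}\|u\|^2 .
\]
\end{prop}

In particular,
\begin{equation}\label{eqn:Gam}
\Gamma_R\le CR^{-1/2}+CR^{-3}\q .
\end{equation}
With (H3), this gives $\q\ge\beta\Gamma_R-CR^{-1/2}$ on every $\D_n$, for $R$ large and then $L$ large. We apply this to two trial states. First let $G(y,x)$ be bounded and Lipschitz, compactly supported in $y$, and zero when $y$ equals some $x_j$. For each position of $y$ in the ordering, $G\psi$ is an element of $\D_{N+1}$. Summing over the positions and using \eqref{eqn:ims} gives
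\begin{equation}\label{eqn:ins}
\ee\int\Big[\frac1\beta|\nabla_{x,y}G|^2+\Big(U(y)+\sum_jV(|y-x_j|)-\beta\Gamma_R+CR^{-1/2}\Big)G^2\Big]\d y\ge0 .
\end{equation}
Next let $G(x)$ be bounded and Lipschitz. For fixed $x_1$, the function $G\psi$ belongs to $\D_{N-1}$. Discarding the kinetic energy of $x_1$, we get
\begin{equation}\label{eqn:rem}
\ee\Big[\frac1\beta|\nabla G|^2-\Big(U(x_1)+\sum_{j>1}V(x_{1j})+\beta\Gamma_R-CR^{-1/2}\Big)G^2\Big]\ge0 .
\end{equation}

It is convenient to control moments through the weight
\[
\varrho_R=1+(x_1)_++\sigma_R,\qquad\sigma_R=R^{-1/2}\int_1^{2R}\Gamma_s\,\d s .
\]
Note that $n(R)\le2R^2\Gamma_R\le CR^{3/2}\sigma_R$ and $\sum_{|x_j|\le4R}\br{x_j}_1^{-1}\le CR^{1/2}\sigma_R$. Different $\varrho_R$ are comparable, with constants depending on $R$.

\begin{lem}\label{lem:mom}
For $k\ge0$, $R,r\ge1$ and $u\in\D$,
\[
\|\varrho_R^k\psi\|_\q\le C_k,\qquad\int\varrho_R^{2k}\sum_{|x_i|\le r}\big(|\del_iu|^2+|\hat A_iu|^2\big)\le C_kr^{5/2}\|\varrho_R^ku\|_\q^2 .
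\]
\end{lem}
\begin{proof}
Proposition \ref{prop:en} and Jensen's inequality give $\sigma_R^3+\varrho_R\le C(1+\q)$. Since $|\nabla\Gamma_s|^2\le4s^{-4}\Gamma_s$, we have $|\nabla\varrho_R|\le C\varrho_R$. Therefore $\|\varrho_R^{k+1/2}\psi\|\le C\|\varrho_R^k\psi\|_\q\le C_k\|\varrho_R^k\psi\|$ by \eqref{eqn:ims}. The first bound follows by induction, after truncating $\varrho_R$.

For the second bound it suffices to take $k=0$. Let $J=\{j:|x_j|\le2r\}$. If $|x_i|\le r$, then
\[
\sum_{j\ne i}x_{ij}^{-1}+\mu=\sum_{j\in J\setminus\{i\}}x_{ij}^{-1}+O(r^{1/2}\sigma_r).
\]
By \eqref{eqn:sq} applied to $J$, the sum of the squares is at most $C\T_r+Cr^{5/2}\sigma_r^3$. Now use Proposition \ref{prop:en}.
\end{proof}

\begin{lem}\label{lem:low}
For $1\le s\le R$ and every $k$,
\[
\limsup_L\pp[n(R)\le cs^{3/2}]\le Cs^{-4}+C_k(s/R)^k,\qquad\limsup_L\ee[w_1^2;\,x_1\ge-R]\le C .
\]
\end{lem}
\begin{proof}
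We may take $s$ large. Use \eqref{eqn:ins} with $R=s$ and
\[
G=F(x)\,\theta(y/s)\min\Big(1,s^{1/2}\min_j|y-x_j|\Big),
\]
where $\theta$ is a bump function supported in $[-2,-1]$. After integration in $y$, the trap contributes at most $F^2(-cs^2+Cs^{1/2}n(3s))$. The pair potential and the gradients of the last two factors contribute at most $CF^2(s^{1/2}n(3s)+s\Gamma_s+s^{-1})$. Hence
\[
\ee[F^2(c-Cs^{1/2}\Gamma_s)]\le Cs^{-1}\ee|\nabla F|^2 .
\]
For $F=(1-s^{1/2}\Gamma_s/2c')_+$ with $c'$ small, we have $|\nabla F|^2\le Cs^{-3}$. So $\pp[\Gamma_s\le c's^{-1/2}]\le Cs^{-4}$. The first claim now follows from $\Gamma_s\le s^{-2}n(R)+2\Gamma_R$ and the moment bounds for $R^{1/2}\Gamma_R$.

Taking $s=R^{3/4}$ shows that $\limsup_L\pp[x_1<-r]\le Cr^{-3}$. By Lemma \ref{lem:mom}, $\pp[x_1>r]\le Cr^{-3}$ uniformly in $L$. Apply that lemma to $\psi$ times a cutoff in $x_1$. It gives $\ee[w_1^2;\,r\le\pm x_1\le2r]\le Cr^{5/2}\pp[\pm x_1\ge r/2]$. Summing over dyadic $r$ proves the second claim.
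\end{proof}

\subsection{Limit points}\label{sec:lp}
These lemmas show that $N\to\infty$ and that $(x_i,w_i)_{i\ge1}$ is tight. We fix a subsequence along which it converges in law, and keep the same notation for the limit. The limiting points are distinct, by Proposition \ref{prop:en}. In the limit $w_1\in L^2$, and $R^{-3/2}n(R)$ is bounded away from $0$ in probability as $R\to\infty$.

Consider sums $\sum_j\phi_1(x_j)$ and $\sum_j\phi_2(x_j)w_j$, where the $\phi$'s are continuous with $|\phi_1|\le C\br x_1^{-2}$ and $|\phi_2|\le C\br x_1^{-3}$. The terms with $|x_j|>r$ contribute $O(r^{-1/2})$ in $L^1$, uniformly in $L$. So these sums converge jointly in law. Sums of the first kind have bounded moments of all orders, and those of the second kind are bounded in $L^2$. Expectations that are polynomially bounded in the former and at most linear in the latter therefore converge. The same remarks apply to $m-\mu$ and its derivatives.

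\section{Convergence calculations}\label{sec:conv}

\subsection{Regularized Hamiltonian}
We first make the Hamiltonian exactly of inverse-square type in a window. Let
\[
W=\sum_{|x_i|\le R}\Big(U(x_i)-\frac\beta4x_i\Big)+\sum_{i<j,\ \min(|x_i|,|x_j|)\le R}\big(V(x_{ij})-gx_{ij}^{-2}\big),
\]
and let $\bar W$ be the same sum with absolute values. Set $K=H_N-E-W$, with form $\kk$.

\begin{lem}\label{lem:reg}
One can choose $R=R_L\to\infty$ so that $\kk\ge c\q-o(1)$. For this choice, $\tp:=(K+1)^{-1}\psi$ is nonnegative, and $K\tp=\psi-\tp$ satisfies $\|\varrho_1^kK\tp\|_\q\to0$ for every $k$.
\end{lem}
\begin{proof}
Fix $R$ and a small $\delta$. Let $s(x)=\min_k[x_{k,k+1}+(x_k+R)_-]$, so that $\T_R\ge cs^{-2}$ when $s\le1$. Choose functions $J_1,J_2$ of $s$ with $J_1^2+J_2^2=1$, supported in $\{s\le\delta\}$ and $\{s\ge\delta^2\}$ respectively. A logarithmic interpolation gives $|\nabla J_1|^2+|\nabla J_2|^2\le C\T_R/\log^2\delta$.

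By (H1) and (H2),
\[
\bar W\le C\T_R,\qquad W_+\le\sum_{i<j}\chi_i\big(V(x_{ij})+\kappa x_{ij}^{-2}\big)+o(1)\T_R .
\]
On the support of $J_1$, the term $CR^{5/2}$ in Proposition \ref{prop:en} is absorbed by $\T_R\ge c\delta^{-2}$. Hence $\q(J_1u)\ge\int(W_++c_0\bar W)J_1^2u^2$, with $c_0>0$ independent of $R$. On the support of $J_2$ we have $\bar W=o(1)\T_R$, and $\q(J_2u)\ge0$.

Add these bounds using \eqref{eqn:ims}, and estimate the multiples of $\T_R$ by Proposition \ref{prop:en}. For every $\eps>0$ and large $L$ we get $W_++c_0\bar W\le(1+\eps)\q+\eps$. So if $R_L\to\infty$ slowly enough,
\[
W_++\tfrac12c_0\bar W\le\q+o(1).
\]
This gives $\kk\ge c\q-o(1)$. It also gives $\bar W\le C\q+o(1)$, and so $\ee\bar W\to0$.

The function $u=\tp-\psi$ solves $(K+1)u=W\psi$. Thus $c\|u\|_\q^2\le C(\ee\bar W)^{1/2}\|u\|_\q$, and $\|u\|_\q\to0$. Formula \eqref{eqn:ims} holds for $\kk$ as well. It gives $\|\varrho_1^k\tp\|_\q^2\le C\br{\varrho_1^{2k}\tp,\psi}+C_k\|\varrho_1^k\tp\|^2$. The induction of Lemma \ref{lem:mom} then bounds $\|\varrho_1^k\tp\|_\q$ for all $k$. Finally, \eqref{eqn:ims} and the Schwarz inequality show that $\|\varrho_1^ku\|_\q\to0$.
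\end{proof}

\subsection{Linear equation for the drift}
On vector-valued functions $v=(v_1,\dots,v_N)$ define
\[
(\A v)_i=\sum_{j\ne i}\frac{v_i-v_j}{x_{ij}^2},\qquad\HH=K+\A,\qquad\E(v)=\sum_i\kk(v_i)+\int\sum_{i<j}\frac{(v_i-v_j)^2}{x_{ij}^2}.
\]
Here $\HH$ is the operator of the form $\E$ on $\D^N$. We write $\1=(1,\dots,1)$. For a function $\omega$ on $\rr$, we write $\omega v$ for the vector $(\omega(x_i)v_i)_i$. Observe that
\begin{equation}\label{eqn:const}
\E(u\1,v)=0\quad\text{whenever}\quad\sum_iv_i=0 .
\end{equation}

\begin{lem}\label{lem:lax}
The vectors $x\tp$ and $A\tp$ belong to $\D^N$. If $v\in\D^N$ and each $v_i$ is supported in $\{|x_i|\le R_L-1\}$, then
\[
\E(x\tp,v)=\br{xK\tp-A\tp,v},\qquad\E(A\tp,v)=\br{AK\tp-\tfrac12\tp\1,v}.
\]
Moreover, for $\lambda>0$ and large $L$, the resolvent $(\HH+\lambda)^{-1}$ preserves the cone $\{v_1\ge\dots\ge v_N\}$.
\end{lem}
\begin{proof}
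The identities are proved in Appendix \ref{a:dom}. If $v$ is in the cone and $v_k=v_{k+1}$, then
\[
(\A v)_k-(\A v)_{k+1}=\sum_{j\ne k,k+1}(v_k-v_j)\big(x_{kj}^{-2}-x_{k+1,j}^{-2}\big)\le0 ,
\]
term by term. So the matrix $e^{-t\A(x)}$ preserves the cone. The scalar semigroup $e^{-tK}$ preserves positivity, and hence the cone. The claim follows from the Trotter product formula for form sums \cite{Kato}.
\end{proof}

\subsection{A one-sided estimate}
Fix $0<\lambda\le1$ and define
\[
h=\lambda^2(\HH+\lambda)^{-1}(x\tp),\qquad e=h-\lambda x\tp-A\tp .
\]
Then $h_1\ge\dots\ge h_N$. For $v$ as in Lemma \ref{lem:lax} with $\sum_iv_i=0$, that lemma gives
\begin{equation}\label{eqn:e}
\E(e,v)+\lambda\br{e,v}=-\br{\lambda xK\tp+AK\tp,v}.
\end{equation}
We will show that $e$ is asymptotically a multiple of $\1$ near the edge. In this subsection $\br x=\br x_{R_0}$ and $\Gamma=\Gamma_{R_0}$, where $R_0$ will depend on $\lambda$. We use the seminorms
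\[
|v|_p^2=\min_{t\in\rr}\sum_i\br{x_i}^{-2p}(v_i-t)^2,\qquad\|v\|_p^2=\int|v|_p^2 .
\]
Square brackets, as in $\omega[x,y]$, denote divided differences.

\begin{lem}\label{lem:dav}
Let $1\le p\le2$, and let $\omega$ satisfy $|\omega|\le\br x^{-p}$ and $|\omega'|\le2\br x^{-p-1}$. Let $\theta$ be a bounded Lipschitz function of the configuration. If $v\in\D^N$ and $\sum_i\omega(x_i)^2v_i=0$ on the support of $\theta$, then
\[
\E(v,\theta^2\omega^2v)\ge\E(\theta\omega v)-C\int\sum_i\big(\theta^2\Gamma\br{x_i}^{-2p}+|\nabla\theta|^2\omega(x_i)^2\big)v_i^2 .
\]
The constant does not depend on $R_0$.
\end{lem}
\begin{proof}
We have the identity
\[
\E(\theta\omega v)-\E(v,\theta^2\omega^2v)=\frac1\beta\sum_i\big\|v_i\nabla\big(\theta\,\omega(x_i)\big)\big\|^2+\int\theta^2\sum_{i<j}\omega[x_i,x_j]^2v_iv_j .
\]
The first sum is bounded as claimed. For the second we use
\begin{equation}\label{eqn:ker}
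\big|\omega[x,y]^2-\omega(x)^2\br y^{-2}-\omega(y)^2\br x^{-2}\big|\le C(\br x\br y)^{-p-1}.
\end{equation}
If $\br x$ and $\br y$ are within a factor $4$, each term obeys this bound. If $\br y\ge4\br x$, the left side is at most
\[
C\big(\br x^{1-2p}\br y^{-3}+\br x^{-p}\br y^{-p-2}+\br x^{-2}\br y^{-2p}\big),
\]
which suffices since $1\le p\le2$. The two subtracted kernels contribute nothing to the sum over all $i,j$, because $\sum_i\omega(x_i)^2v_i=0$. The remainder and the diagonal terms are bounded by $C(\sum_i\br{x_i}^{-p-1}|v_i|)^2\le C\Gamma\sum_i\br{x_i}^{-2p}v_i^2$.
\end{proof}

By \eqref{eqn:Gam} and Lemma \ref{lem:reg}, we can fix $R_0$ so that $2C\Gamma\le\kk+\lambda/2$ for large $L$. Here $C$ is the constant of Lemma \ref{lem:dav}.

\begin{prop}\label{prop:loc}
We have $\|e\|_2\le C_\lambda$. For every $M$, the integral of $|e|_2^2$ over $\Omega_M=\{\Gamma\le M,\ \min_i|x_i|\le M\}$ tends to $0$.
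\end{prop}
\begin{proof}
Let $p=15/8$ and first take $\omega=\br x^{-p}$. Let $v$ be $h$ minus its average with weights $\omega(x_i)^2$. Test the equation for $h$ against $\omega^2v$. By \eqref{eqn:const} and Lemma \ref{lem:dav} with $\theta=1$, we get $\|h\|_p\le2\lambda\|x\tp\|_p$. Summing over dyadic scales $r$ with Lemma \ref{lem:mom} gives
\[
\|xu\|_p^2+\|Au\|_p^2\le C\sum_r\big(r^{2-2p+3/2}+r^{-2p+5/2}\big)\|u\|_\q^2\le C\|u\|_\q^2 .
\]
Thus $\|e\|_2\le\|e\|_p\le C_\lambda$, and $\|\lambda xK\tp+AK\tp\|_p\to0$.

Now take $\omega=(\br x^{-2}-r^{-2})_+$ with $r$ large. Take $0\le\theta\le1$ equal to $1$ on $\Omega_M$, supported in $\Omega_{2M}$, with $|\nabla\theta|^2\le C/M$. Let $v$ be $e$ minus its average with weights $\omega(x_i)^2$. These weights have sum at least $c_M>0$ near $\Omega_{2M}$, once $r$ is large. So on $\Omega_{2M}$ this average is within $C_M|e|_p$ of the minimizing $t$ in $|e|_p$. Consequently
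\[
\sum_i\omega(x_i)^2v_i^2\le|e|_p^2,\qquad\sum_i\br{x_i}^{-4}v_i^2\le2\sum_i\omega(x_i)^2v_i^2+C_Mr^{-1/4}|e|_p^2 .
\]
For large $L$ we may test \eqref{eqn:e} against $\theta^2\omega^2v$. Lemma \ref{lem:dav}, with exponent $2$, gives
\[
\frac\lambda2\|\theta\omega v\|^2\le o(1)+\big(CM^{-1}+C_Mr^{-1/4}\big)\|e\|_p^2 .
\]
Letting $r\to\infty$, we find $\limsup_L\int_{\Omega_M}|e|_2^2\le C_\lambda/M$. The left side increases with $M$, so it vanishes.
\end{proof}

Set $d_i=w_1-w_i$. Proposition \ref{prop:loc} and Lemma \ref{lem:reg} imply that $(h_1-h_i)/\psi-\lambda x_{1i}-d_i\to0$ in probability. Since $h_1\ge h_i$ and $\lambda$ is arbitrary,
\begin{equation}\label{eqn:LY}
d_i\ge0\quad\text{almost surely in the limit.}
\end{equation}
We also need an integrated version. Suppose that the functions $c_i$ vanish when $n(R)=0$, and that $\int\varrho_1^k\sum_i\br{x_i}^4c_i^2$ is bounded in $L$ for each $k$. Then
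\begin{equation}\label{eqn:repl}
\sum_i\br{h_1-h_i,c_i}=\sum_i\br{(\lambda x_{1i}+d_i)\psi,c_i}+o(1).
\end{equation}
Indeed, $|\sum_i(e_1-e_i)c_i|\le C\varrho_1^3|e|_2(\sum_i\br{x_i}^4c_i^2)^{1/2}$, with $C$ depending on $R$ and $\lambda$. We apply Proposition \ref{prop:loc} on $\Omega_M$ and the moment assumption off $\Omega_M$.

\subsection{Proof of Theorem \ref{thm:drift}}\label{sec:liou}
Let $\phi(x)=\phi_0(x/R)$. Here $\phi_0\ge0$ is smooth, supported in $[-1,1]$, equal to $1$ on $[-\frac12,\frac12]$, and nondecreasing on $(-\infty,0]$. Put $\N=\sum_i\phi(x_i)$. A direct calculation gives $\HH(\phi\tp\1)=\phi(K\tp)\1-k$, where
\[
k_i=\phi'(x_i)A_i\tp+\Big(\frac1\beta\phi''(x_i)+\sum_{j\ne i}\phi[x_i,x_i,x_j]\Big)\tp .
\]
We can write
\begin{equation}\label{eqn:k}
k_i=\phi'(x_i)\hat A_i\tp+\big(\N\br{x_i}_R^{-2}+r_i\big)\tp,\qquad|r_i|\le CR^{5/2}\varrho_R\br{x_i}_R^{-3}.
\end{equation}
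For $|x_i|>2R$ this follows from $k_i=\sum_j\phi(x_j)x_{ij}^{-2}\tp$. For $|x_i|\le2R$, the terms with $|x_j|\le4R$ are each $O(R^{-2})$. The other terms equal $-\phi'(x_i)x_j/(1+x_j^2)+O(x_j^{-2})$, and they cancel the corresponding part of $\phi'(x_i)\mu$.

Test the equation for $h$ against $\N\tp(1,0,\dots,0)-\phi\tp\1$. With $D_i=h_1-h_i\ge0$, this gives
\[
\int\N\tp\sum_{i>1}\frac{D_i}{x_{1i}^2}+\sum_i\br{D_i,\phi(x_i)(K+\lambda)\tp-k_i}=\lambda^2\int\tp^2\sum_i\phi(x_i)x_{1i}.
\]
Replacing $x_{1i}^{-2}$ by $(1+x_{1i}^2)^{-1}$ decreases the left side. After combining this term with $\N\br{x_i}_R^{-2}$ from \eqref{eqn:k}, the coefficient of $D_i$ decays like $|x_i|^{-3}$. So \eqref{eqn:repl} applies. The resulting terms that contain $\lambda$ are at most $C_R\lambda$. Since $\lambda$ is arbitrary,
\begin{equation}\label{eqn:hf0}
\limsup_L\ee\Big[\sum_id_i\Big(\frac\N{1+x_{1i}^2}-\frac\N{\br{x_i}_R^2}-r_i\Big)+\sum_i\phi'(x_i)w_i^2-w_1\sum_i\phi'(x_i)w_i\Big]\le0 .
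\end{equation}
The function $\phi'$ is negative only to the right of $R/2$. Hence $\ee\sum_i\phi'(x_i)w_i^2\ge-C$, by Lemma \ref{lem:mom}. The last term has expectation $O(R)$, by the Schwarz inequality and Lemmas \ref{lem:mom} and \ref{lem:low}. The first sum is linear in the $w_i$, so it passes to the limit. There we use \eqref{eqn:LY} and the bound
\[
\frac1{1+x_{1i}^2}-\frac1{\br{x_i}_R^2}\ge\frac{\mathbf 1_{\{|x_i|\le R\}}}{1+x_{1i}^2}-C\frac{R+|x_1|}{\br{x_i}_R^3}.
\]
Note that $|x_1|\le R\varrho_R$ when $\N\ne0$. We obtain
\begin{equation}\label{eqn:hf}
\ee\Big[\frac\N{R^{3/2}}\sum_{|x_i|\le R}\frac{d_i}{1+x_{1i}^2}\Big]\le C\,\ee[\varrho_R^2\Sigma_R]+CR^{-1/2},\qquad\Sigma_R:=\sum_i\frac{R\,d_i}{\br{x_i}_R^3}.
\end{equation}
We have $\Sigma_R\le|w_1|\Gamma_R+(R^2\Gamma_R\sum_i\br{x_i}_R^{-4}w_i^2)^{1/2}$. By Lemma \ref{lem:mom}, $\varrho_R^2\Sigma_R$ is therefore bounded in $L^{3/2}$, uniformly in $R$.

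The right side of \eqref{eqn:hf} is thus bounded. Since $R^{-3/2}\N$ is bounded away from $0$ in probability, the nonnegative series $\Xi=\sum_id_i/(1+x_{1i}^2)$ converges almost surely. Dominated convergence then gives $\Sigma_R\to0$ almost surely. By uniform integrability, the right side of \eqref{eqn:hf} tends to $0$. Hence $\Xi=0$, and all the $w_i$ are equal in the limit. Since the subsequence was arbitrary, the theorem follows. \qed

\subsection{A sum rule}
\begin{lem}\label{lem:sum}
Let $\Phi$ be smooth and supported in $[-R,R]$, with $|\Phi^{(k)}|\le R^{1-k}$ for $k\le4$. Then $F=\sum_i\Phi(x_i)$ satisfies $\limsup_L\ee|\L F|^2\le CR$.
\end{lem}
\begin{proof}
Let $B=\sum_i(\Phi'(x_i)\del_i+\frac12\Phi''(x_i))$, so that $\psi\L F=\frac2\beta B\psi$. The unitary group $T_s=e^{sB}$ transports all particles along the flow of $\Phi'$. It moves particles only inside the window where $K$ is explicit. Changing variables, we see that $\kk(T_s\tp)$ is twice differentiable in $s$. Its second derivative at $0$ is at most
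\[
CR^{-2}\int\Big(\sum_i\chi_i|\del_i\tp|^2+\T_R\tp^2\Big)\le CR^{1/2}.
\]
Next, by unitarity,
\[
\sum_\pm\kk(T_{\pm s}\tp-\tp)=\sum_\pm\big(\kk(T_{\pm s}\tp)-\kk(\tp)\big)+2\br{(T_s-1)K\tp,(T_s-1)\tp}.
\]
Divide by $s^2$ and let $s\to0$. Lower semicontinuity gives $B\tp\in\D$ and $\kk(B\tp)\le CR^{1/2}+o(1)$, since $\|BK\tp\|\to0$. Also $\kk(F\tp)\le CR^{3/2}+o(1)$, by \eqref{eqn:ims}. Finally $K(F\tp)=FK\tp-\frac2\beta B\tp$, so
\[
\tfrac2\beta\|B\tp\|^2=-\kk(F\tp,B\tp)+o(1)\le CR+o(1)
\]
by the Schwarz inequality. Lemma \ref{lem:reg} allows us to replace $\tp$ by $\psi$.
\end{proof}

\section{Properties of the limit}\label{sec:limit}

We now work with the limit of Section \ref{sec:lp}. Let $w$ be the common value of the $w_i$, and set
\[
Y(z)=m(z)-\mu-w,\qquad P=Y^2+\Big(\frac2\beta-1\Big)Y' .
\]
By \eqref{eqn:Lm}, $\L(m(z)-m(z'))$ converges to $\frac12(P'(z)-P'(z'))$, and $\L m'(z)$ converges to $\frac12P''(z)$.

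\subsection{Loop equation and rigidity}
\begin{lem}\label{lem:aS}
There are random variables $a>0$ and $S\in\rr$ such that $P(\i R)-a\i R+S$ and $P'(\i R)-a$ tend to $0$, almost surely and in $L^2$. Moreover, almost surely
\begin{equation}\label{eqn:YR}
Y(z)=\lim_{R\to\infty}Y^R(z),\qquad Y^R(z):=m(z)-\Re m(\i R)+\Im m(\i R).
\end{equation}
\end{lem}
\begin{proof}
Decompose $(x-\i R)^{-2}$ by a smooth partition of unity at the scales $r=2^kR$. Each piece is $O(r^{-3})$ times a function as in Lemma \ref{lem:sum}. The pieces with $r>r_0$ contribute $O(r_0^{-1})$ to $\L m'$ in $L^1$, uniformly in $L$, by Lemma \ref{lem:mom}. Hence $\|P''(\i R)\|_{L^2}\le CR^{-5/2}$. Integrating twice gives the two limits, with $a$ and $S$ possibly complex.

The function $P$ is holomorphic and polynomially bounded in the right half-plane outside a disc, and $P(\bar z)=\overline{P(z)}$. Apply the theorems of Phragm\'en and Lindel\"of, first to $P/z$ and then to $P-az$. They show that the limits along the two imaginary half-axes agree, and hold uniformly in the half-plane. So $a$ and $S$ are real. Since $Y$ is real and $Y'\to0$ far along the positive axis, $a\ge0$.

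Since $|Y'(\i R)|\le\Gamma_R\to0$, we have $Y(\i R)^2=a\i R-S+o(1)$. The bound $\Im Y(\i R)\ge n(R)/2R$ now gives $a>0$. Finally $Y^R-Y=\Im Y(\i R)-\Re Y(\i R)\to0$.
\end{proof}

Thus $Y$, $a$ and $S$ are functions of the configuration. Adding a particle at $y$ adds $(y-z)^{-1}$ to $Y$ and does not change $a$ or $S$. Below, $f=f(a,S)$ always denotes a smooth function with compact support in $(0,\infty)\times\rr$.

We next specify our test functions. Start with bounded $C^1$ functions $G$, with bounded derivatives, of finitely many $x_i$ and finitely many sums $\sum_j\phi(x_j)$ with $|\phi|+|\phi'|\le C\br x_1^{-2}$. We allow these data to depend smoothly on a variable $y$ in a compact set, which may be $x_1$. By Section \ref{sec:lp}, the following relations pass to the limit for such $G$:
\begin{itemize}
\item the identity $\ee[G\,\L m']=-\beta^{-1}\ee[\nabla G\cdot\nabla m']$;
\item the identity $\ee[\del_iG]=-\beta\ee[b_iG]$, if $G$ is supported where $x_1,\dots,x_{i+1}$ are bounded and separated;
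\item the inequalities \eqref{eqn:ins} and \eqref{eqn:rem}, with $U=\beta x/4$ and $V=gr^{-2}$, if $G$ is supported where $y$ (respectively $x_1$) lies a fixed distance to the right of the other particles.
\end{itemize}
These relations are stable under bounded convergence of $G$ in probability together with $L^2$ convergence of $\nabla G$.

Now $Y^R(z)$ is a sum of the allowed type, and $|\nabla m(\i R)|^2\le R^{-2}\Gamma_R$. So $G$ may also depend on $Y$ and on its integrals along paths that stay away from the particles, with $\del_jY(z)=-(x_j-z)^{-2}$. Next, $(a,S)$ is the limit of $(R^{-1}\Im Y(\i R)^2,-\Re Y(\i R)^2)$. Where this pair is bounded, its gradient has squared length at most $CR^{-1}\Gamma_R$. So $G$ may contain a factor $f$ and depend smoothly on $(a,S)$, which are treated as constants when differentiating. Unbounded test functions will be reached by a cutoff in $|Y(\i)|$ and dominated convergence.

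Integrating the first relation twice from $\i\infty$ gives the loop equation
\begin{equation}\label{eqn:loop}
\ee\big[G\,(P(z)-az+S)\big]=\frac2\beta\,\ee\sum_j\frac{\del_jG}{x_j-z}.
\end{equation}
In the second relation, $b_i=\sum_{j\le k,j\ne i}x_{ij}^{-1}-Y_{>k}(x_i)$ for $i\le k$. Here $Y_{>k}$ is the function \eqref{eqn:YR} of the configuration $(x_j)_{j>k}$. Hence, given that configuration, the top $k$ particles have density proportional to
\begin{equation}\label{eqn:dlr}
\prod_{i<j\le k}x_{ij}^\beta\ \prod_{i\le k}\exp\Big(-\beta\int^{x_i}Y_{>k}\Big)\qquad\text{on }\{x_1>\dots>x_k>x_{k+1}\}.
\end{equation}

\begin{lem}\label{lem:ll}
For every $f$ there are $c,C>0$ such that, for $\eta=\Im z\ge1/2$ and $\Re z\le4\eta$,
\[
\ee\big[f^2\exp\big(c\eta^2|Y(z)-\sqrt{az-S}|^2\big)\big]\le C .
\]
\end{lem}
\begin{proof}
Let $Z=Y^2-az+S$, let $k\ge1$, and put $t=(|Z|/(1+|Z|/M))^{2k-1}$. Use \eqref{eqn:loop} with $G=f^2t\bar Z/|Z|$. Since $|Y'|\le|Y|/\eta$ and $\sum_j|x_j-z|^{-3}\le|Y|/\eta^2$,
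\[
\ee[f^2t|Z|]\le C\,\ee\Big[f^2t\Big(\frac{|Y|}\eta+\frac{k|Y|^2}{\eta^2|Z|}\Big)\Big].
\]
We have $|Y|^2\le C|z|+|Z|$. So the integrand on the right, including $C$, is at most half of that on the left once
\[
|Z|\ge\Lambda:=C'\big(\sqrt{k|z|}/\eta+k/\eta^2\big).
\]
Letting $M\to\infty$ gives $\ee[f^2|Z|^{2k}]\le C\Lambda^{2k}$. In the stated domain $\Im\sqrt{az-S}\ge c|z|^{1/2}$, and $\Im Y>0$. Therefore $|Y-\sqrt{az-S}|\le C\min(|Z||z|^{-1/2},|Z|^{1/2})$. Use the first bound if $k\le|z|\eta^2$, and the second otherwise. In both cases $\ee[f^2|Y-\sqrt{az-S}|^{2k}]\le(Ck/\eta^2)^k$, which proves the claim.
\end{proof}

\subsection{Density and position of the edge}
\begin{prop}\label{prop:aS}
Almost surely, $a=1$ and $S=0$.
\end{prop}

For a fixed large $R$, define
\[
\zeta(z)=\Big|\exp\Big(-\int_{\i R}^zY\Big)\Big|,\qquad\gamma_j=\Re\frac1{x_j-\i R}.
\]
This is the modulus of a normalized characteristic polynomial. For real $y$,
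\begin{equation}\label{eqn:zeta}
\del_y\log\zeta(y)=-Y(y),\qquad\del_j\log\zeta(y)=\frac1{x_j-y}-\gamma_j,\qquad\frac{\zeta(y)}{\zeta(y+\i s)}=\prod_j\frac{|y-x_j|}{|y+\i s-x_j|}.
\end{equation}
Note that $\sum_j\gamma_j^2\le\Gamma_R$. For a trial function $G$, we write $\ee_G$ for the average with weight $G^2$, normalized to be a probability.

\medskip\noindent{\bf Step 1: removing a particle.}
Let $X^i$ be the configuration without $x_i$, and let $\zeta^i$ be its function $\zeta$. Define a measure $Q$ on configurations by
\[
\int F\,\d Q=\ee\sum_i\frac{F(X^i)\,\nu(x_i,X^i)}{\zeta^i(x_i)^\beta}.
\]
Here $\nu(\cdot,X)$ is a probability density that vanishes below some fixed level. The right side does not depend on $\nu$. To see this, restrict to the event that $x_{k+1}$ lies below the level. The dependence of \eqref{eqn:dlr} on $x_i$ is exactly canceled by $\zeta^i(x_i)^\beta$, so $\nu$ integrates to $1$. Then let $k\to\infty$.

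In particular $\int f^2\d Q>0$ whenever $\ee f^2>0$. This integral is also finite. Take $\nu$ proportional to $\zeta^\beta$ on $[0,1]$. By \eqref{eqn:zeta} with $s=1$, we have $\int_0^1\log\zeta^i\ge-C_R(1+|Y(\i)|)$ when $x_i\in[0,1]$. Jensen's inequality and Lemma \ref{lem:ll} then give
\[
\int f^2\,\d Q\le\ee\big[f^2n(1)e^{C_R(1+|Y(\i)|)}\big]<\infty .
\]

For the rest of this step, a tilde refers to the configuration $X^1$, and sums run over $j\ge2$. Let $T$ be large and let $F=f\,\theta(x_2/T)$. Here $\theta$ is a smooth cutoff, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\rho$ be smooth and supported in $[2T,3T]$, with $\int\rho^2=1$ and $\int\rho'^2\le CT^{-2}$. We take
\[
G=\rho(y)\,F\,\tilde\zeta(y)^{-\beta/2},\qquad y=x_1 .
\]
All quantities below are bounded by $e^{C_{R,T}(1+|Y(\i)|)}$ on the support of $G$, so Lemma \ref{lem:ll} justifies this choice. Under $\ee_G$, the variable $y$ has density $\rho^2$ and is independent of $X^1$, whose law is proportional to $F^2Q$. Put $\delta=\frac2\beta\rho'(y)/\rho(y)$ and $\gamma_j'=\gamma_j+\frac2\beta\del_jF/F$. Multiplied by $4/\beta$, the inequality \eqref{eqn:rem} reads
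\begin{equation}\label{eqn:r1}
\ee_G\Big[(\tilde Y(y)+\delta)^2+\sum_j\Big(\gamma_j'-\frac1{x_j-y}\Big)^2-y-\Big(2-\frac4\beta\Big)\tilde Y'(y)-4\Gamma_R\Big]\ge-CR^{-1/2}.
\end{equation}
Integration by parts in $y$ gives $\beta\ee_G[\delta\tilde Y(y)]=-\ee_G\tilde Y'(y)$. We claim also that
\begin{equation}\label{eqn:r2}
\ee_G\big[\tilde P(y)-ay+S\big]=2\,\ee_G\sum_j\frac{\gamma_j'}{x_j-y}.
\end{equation}
Apply \eqref{eqn:loop} at a real point $z\in[2T,3T]$, with the test function $\rho(x_1-2T)^2F^2\tilde\zeta(x_1)^{-\beta}$. No particle is near $z$ on its support. On the left side,
\[
P(z)-\tilde P(z)=\frac{2\tilde Y(z)}{x_1-z}+\frac{2/\beta}{(x_1-z)^2}.
\]
On the right side, after an integration by parts in $x_1$, the first particle contributes $2\tilde Y(x_1)/(x_1-z)+\frac2\beta(x_1-z)^{-2}$. The other particles contribute
\[
2\sum_j\frac{\gamma'_j}{x_j-z}-2\,\frac{\tilde Y(x_1)-\tilde Y(z)}{x_1-z}.
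\]
The terms containing $x_1$ cancel. Averaging over $z$ with density $\rho^2$ gives \eqref{eqn:r2}.

Insert these two identities in \eqref{eqn:r1}. All terms with $\tilde Y$ and $\tilde Y'$ cancel, and we are left with
\[
\ee_G\Big[(a-1)y-S+\delta^2+\sum_j\gamma_j'^2-4\Gamma_R\Big]\ge-CR^{-1/2}.
\]
Since $0<\int f^2\d Q<\infty$, the terms coming from $\rho'$ and $\nabla F$ vanish as $T\to\infty$. Therefore
\begin{equation}\label{eqn:r3}
\liminf_{T\to\infty}\ee_G[(a-1)y-S]\ge-CR^{-1/2},
\end{equation}
where $C$ does not depend on $f$ or $R$. As $y\ge2T$, this is impossible for $f$ supported in $\{a<1\}$. Hence $a\ge1$ almost surely.

\medskip\noindent{\bf Step 2: a virial identity.}
We return to finite $L$ and to the notation of Section \ref{sec:liou}. Take $v=\phi\tp\1$ in the second identity of Lemma \ref{lem:lax}. In the two terms that contain $K\tp$ we may replace $A$ by $\hat A$, since $\mu$ cancels between them. They are then $o(1)$. This gives
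\[
\frac12\int\N\tp^2=\br{A\tp,k}+o(1).
\]
For a function $F$ write $\Lambda_F=\frac2\beta\nabla F\cdot\nabla+\frac1\beta\Delta F$, so that $\Lambda_F\psi=\psi\L F$. We have $\sum_ik_i=\Lambda_\N\tp$. Integration by parts gives $\br{\mu\tp,\Lambda_\N\tp}=\br{\N\tp,\Lambda_\mu\tp}$. Hence $\br{A\tp,k}=\br{\hat A\tp,k}+\br{\N\tp,\Lambda_\mu\tp}$.

By \eqref{eqn:k} and \eqref{eqn:Lm}, the coefficients of order $x_i^{-2}$ cancel between these two terms. So we may replace $\tp$ by $\psi$, and obtain
\[
\frac12\ee\N=\ee\Big[\sum_i\phi'(x_i)w_i^2+\sum_ir_iw_i+\N\Big(\sum_i\frac{w_i}{\br{x_i}_R^2}+\L\mu\Big)\Big]+o(1).
\]
The first sum has expectation at least $-C$, as before. The last bracket converges to $w\Gamma_R+\frac12\Re P'(\i)$. Since $\sum_i|r_i|+\N\Gamma_R\le CR\varrho_R^2$ and $w\in L^2$, we find in the limit that
\[
\ee\N\ge\ee[\N\Re P'(\i)]-CR .
\]
Differentiating \eqref{eqn:loop} in $z$ gives $\ee[\N(P'(\i)-a)]=O(1)$. Hence $\ee[R^{-3/2}\N(a-1)]\le CR^{-1/2}$. We know that $a\ge1$ and that $R^{-3/2}\N$ is bounded away from $0$ in probability. So $a=1$ almost surely.

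Now take $f$ supported in $\{S>\eps\}$ in \eqref{eqn:r3}, with $R$ large. This shows that $S\le0$ almost surely.

\medskip\noindent{\bf Step 3: inserting a particle.}
In \eqref{eqn:ins} we take
\[
G(y,x)=f\,\mathbf 1_{\{y>x_1\}}\,\zeta(y)^{\beta/2}\,e^{-\eps\beta\br y_1/2}.
\]
We first check that this is allowed. Let $z_y=y+\i(1+y_+)$. Join $\i R$ to $z_y$ by a path in the domain of Lemma \ref{lem:ll} with $\int|\d z|/\Im z\le C_R\log(2+|y|)$. On the support of $f$, we have $-\Re(z_y-S)^{3/2}\le C(1+|y|^{1/2})$. So Lemma \ref{lem:ll} and Jensen's inequality give
\[
\ee[f^2\zeta(z_y)^p]\le C_pe^{C_p|y|^{1/2}}\qquad\text{for every }p>0 .
\]
With $t=y-x_1>0$, \eqref{eqn:zeta} gives $\zeta(y)\le\min(t,1)\zeta(z_y)$. Also
\[
Y(y)^2+Y'(y)\le C(1+t^{-2})\br y_1^C(1+|Y(\i)|)^2 .
\]
Since $\beta>1$, the singularity $t^{\beta-2}$ is integrable. By H\"older's inequality, every term below is integrable in $(y,x)$. A cutoff to $t\ge t_0$ costs $O(t_0^{\beta-1})$ and can be removed. The same bounds allow us to let $z\to y$ in \eqref{eqn:loop}, after integration in $y$.

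Put $\xi_j=(x_j-y)^{-1}-\gamma_j$ and $\delta=-\eps y/\br y_1$. Then \eqref{eqn:ins}, integration by parts in $y$, and \eqref{eqn:loop} give, respectively,
\begin{gather*}
\ee_G\Big[(Y(y)-\delta)^2+\sum_j\xi_j^2+y+\Big(2-\frac4\beta\Big)Y'(y)-4\Gamma_R\Big]\ge-CR^{-1/2},\\
\ee_GY'(y)=\beta\,\ee_G[Y(y)^2-\delta Y(y)],\qquad\ee_G[P(y)-y+S]=2\,\ee_G\sum_j\frac{\xi_j}{x_j-y}.
\end{gather*}
We also have $\sum_j\xi_j^2-2\sum_j\xi_j/(x_j-y)=\sum_j\gamma_j^2-Y'(y)$. Once more all terms with $Y$ and $Y'$ cancel, and
\[
\ee_G\Big[S+\delta^2+\sum_j\gamma_j^2-4\Gamma_R\Big]\ge-CR^{-1/2}.
\]
Thus $\ee_GS\ge-\eps^2-CR^{-1/2}$. This is impossible for $f$ supported in $\{S<-2\eps^2\}$, once $R$ is large. Hence $S\ge0$ almost surely, and Proposition \ref{prop:aS} is proved. \qed

\subsection{The limiting equation: proof of Theorem \ref{thm:mr}}
We use the following result of Huang and Zhang \cite[Theorem 1.15]{HZ}.

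\begin{thm}\label{thm:hz}
Let $(Y_t)_{t\in\rr}$ be a process of Nevanlinna functions, continuous for locally uniform convergence, whose representing measures are locally finite sums of unit masses. Assume the following.
\begin{enumerate}
\item[(i)] There are $\mathfrak d>0$, times $t_j\to-\infty$ and tight random variables $C_j$ such that the poles of $Y_{t_j}$ are at most $C_j$, and
\[
|Y_{t_j}(z)-\sqrt z|\le C_j\frac{(\Im\sqrt z)^{1-\mathfrak d}}{\Im z}\qquad\text{for }\Im z\ge C_j\sqrt{1+(\Re z)_+}.
\]
\item[(ii)] We have $\d Y_t=\d M_t+\big[(\frac1\beta-\frac12)Y_t''+Y_tY_t'-\frac12\big]\d t$. Here the $M_t(z)=\overline{M_t(\bar z)}$ are continuous martingales with
\[
\d\br{M(z),M(z')}_t=\frac2\beta\,\del_z\del_{z'}\frac{Y_t(z)-Y_t(z')}{z-z'}\,\d t
\]
for non-real $z,z'$, extended by continuity to $z=z'$.
\end{enumerate}
Then the ordered poles of $Y_t$ have the law of the Airy$_\beta$ line ensemble.
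\end{thm}

The process $x(t)$ is reversible. So the forward-backward martingale decomposition \cite{LZ} and the BDG inequality give, for smooth $F$,
\begin{equation}\label{eqn:LZ}
\ee\sup_{0\le s\le t}|F(x(s))-F(x(0))|^4\le Ct^2\,\ee|\nabla F|^4 .
\end{equation}
With $F=x_i$ this shows that the trajectories are tight. We pass to a further subsequence along which they converge. With $F=\Gamma_R$ it shows that $\Gamma_R\to0$ in probability as $R\to\infty$, uniformly on compact time intervals and in $L$. Hence the statistics $Y^R_t(z)$ of \eqref{eqn:YR} converge jointly with the trajectories, to continuous processes.

For $R'\ge R$, the difference $Y^R-Y^{R'}$ does not depend on $z$, and $\ee|\nabla(Y^R-Y^{R'})|^4\le CR^{-5}$. By \eqref{eqn:LZ} and Lemma \ref{lem:aS}, $Y^R_t$ converges as $R\to\infty$, in probability and locally uniformly in $t$. The limit $Y_t$ is a stationary continuous process of Nevanlinna functions. Its poles are the $x_i(t)$, and $Y_0$ is the function studied above.

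We verify (ii). For finite $L$, the process $Y^R_t(z)-\int_0^t\L Y^R(z)\,\d s$ is a martingale. Its brackets are $\frac2\beta\int\nabla Y^R(z)\cdot\nabla Y^R(z')\,\d s$. Jointly with the configuration, $\L Y^R(z)$ converges in law to
\[
\tfrac12\big(P'(z)-\Re P'(\i R)+\Im P'(\i R)\big),
\]
which is a function of the configuration. By uniform integrability, $\L Y^R(z)$ can therefore be approximated in $L^1$, uniformly for large $L$, by bounded continuous functions of finitely many particles. By stationarity the time integrals converge, and the martingale property passes to the limit.

Now let $R\to\infty$. Since $P'(\i R)\to a=1$ in $L^2$, the drift tends to $\frac12P'(z)-\frac12$. The bracket density tends to $\frac2\beta\sum_j(x_j-z)^{-2}(x_j-z')^{-2}$. This is (ii).

We verify (i), with $\mathfrak d=1/2$. By stationarity it suffices to find an almost surely finite constant at time $0$. Write $\eta=\Im z$. By Lemma \ref{lem:ll} and Proposition \ref{prop:aS}, the function $|z|^{-3}|\eta(Y-\sqrt z)|^{12}$ is almost surely integrable over the domain of that lemma. The mean value inequality then gives a random $C_*$ with
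\[
|Y(z)-\sqrt z|\le C_*|z|^{1/4}/\eta\qquad\text{for }\eta\ge1,\ \Re z\le\eta .
\]
This is the required bound in that region, since $\Im\sqrt z\ge c|z|^{1/2}$ there. It also shows that $z^{3/4}(Y-\sqrt z)$ is bounded far out on the rays $\arg z=\pm\pi/4$. By Phragm\'en--Lindel\"of, it is bounded for large $|z|$ in the sector between them. There $(\Im\sqrt z)^{1/2}/\eta\ge c|z|^{-3/4}$, so (i) holds.

By Theorem \ref{thm:hz}, every subsequential limit is the Airy$_\beta$ line ensemble. \qed

\appendix
\section{Proof of the local energy estimate}\label{a:en}
We prove Proposition \ref{prop:en}, dropping the subscript $R$. Let $\tau=R^{-5/2}\T\ge1$.

If $k$ particles lie in an interval of length $r$, then the inverse squares of their $k-1$ gaps have sum at least $(k-1)^3/r^2$. For $r\ge R$ this gives $n(r)\le Cr^{5/3}R^{-1}\T^{1/3}$. Summing over dyadic $r$ yields $\Gamma\le CR^{-1/2}\tau^{1/3}$, which is the first claim.

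Next take $r=\T^{2/5}$. There are at most $C(r^2\T)^{1/3}$ particles in $[-R,r]$, and at most $\T/r$ particles to the right of $r$. Those to the left of $-R$ contribute at most $CR^2\Gamma$ to $\sum_i\chi_i$. Hence $\sum_i\chi_i\le CR^{3/2}\tau^{3/5}$, and
\begin{equation}\label{eqn:sub}
R^3\Gamma+(1+\Gamma)\sum_i\chi_i\le CR^{5/2}\tau^{14/15}\le\eps\T+C_\eps R^{5/2}.
\end{equation}

Let $u\in\D_n$ and $0\le k\le n$. For fixed $x_1,\dots,x_k$, the function $u$ extends by zero to an element of $\D_{n-k}$. By (H3),
\begin{equation}\label{eqn:cut}
\q(u)+\|u\|^2\ge\sum_{i\le k}\int\Big[\frac1\beta|\del_iu|^2+\Big(U(x_i)+\sum_{j>i}V(x_{ij})\Big)u^2\Big].
\end{equation}
We apply this to $\sqrt{p_k}\,u$, where $p_k=\chi_k-\chi_{k+1}$ with $\chi_0=1$ and $\chi_{n+1}=0$. Note that $\sum_{k\ge i}p_k=\chi_i$.

To bound the localization error, use $|\chi'|\le C\chi/\br x$ and $|\chi''|\le C\chi/R^2$. For $t\in\{x_k,x_{k+1}\}$ these give
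\[
p_k\ge\tfrac12\chi'(t)\min\big(x_{k,k+1},\,cR^2\chi'(t)/\chi(t)\big).
\]
Therefore, with $x_{n,n+1}=\infty$,
\[
I:=\sum_k|\nabla\sqrt{p_k}|^2\le C\sum_{k\ge1}\chi_k\Big(\frac1{R\,x_{k,k+1}}+\frac1{R^2}\Big)\le\eps\T+C_\eps\sum_k\chi_k .
\]
Summing \eqref{eqn:cut} over $k$ gives
\[
\q(u)+\int(1+I/\beta)u^2\ge\frac{\mathcal K}\beta+\int\Big(\sum_i\chi_iU(x_i)+\sum_{i<j}\chi_iV(x_{ij})\Big)u^2,\qquad\mathcal K:=\sum_k\sum_{i\le k}\|\del_i(\sqrt{p_k}u)\|^2 .
\]
We have $\mathcal K\ge\int(\frac12\sum_i\chi_i|\del_iu|^2-Iu^2)$. By \eqref{eqn:hardy} in the first $k$ variables, also $\mathcal K\ge\frac12\int\sum_{i<j}\chi_jx_{ij}^{-2}u^2$.

If $x_{ij}\le\eps'\br{x_j}$, then $\chi_i\le(1+C\eps')\chi_j$. So
\[
\sum_{i<j}\chi_ix_{ij}^{-2}\le(1+C\eps')\sum_{i<j}\chi_jx_{ij}^{-2}+\eps'^{-2}\Gamma\sum_i\chi_i .
\]
Since $\kappa<1/(2\beta)$, for a small fixed $\eps'$ we get
\[
\frac{\mathcal K}\beta\ge c\,\mathcal K+\int\Big((\kappa+c)\sum_{i<j}\chi_ix_{ij}^{-2}-C\,\Gamma\sum_i\chi_i\Big)u^2 .
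\]
Finally, (H2) gives $\sum_i\chi_iU(x_i)\ge c\sum_i\chi_i\br{x_i}-CR^3\Gamma$. All error terms are absorbed by \eqref{eqn:sub} with $\eps$ small. \qed

\section{Approximation and operator domains}\label{a:dom}

\noindent{\bf Reduction to (H4).}
Fix $L$. Replace $V$ by $gr^{-2}$ for $r<1/M$, and replace $U$ by $x^2$ for $|x|>M$. For large $M$ this preserves (H1) and (H2), and (H4) now holds.

As $M\to\infty$, the forms converge on $C_c^\infty$. By \eqref{eqn:hardy}, their sublevel sets lie in a common compact subset of $L^2$. Each form is, up to a constant, the sum of a fixed coercive form, namely $\beta^{-1}\|\nabla u\|^2-\kappa\int\sum x_{ij}^{-2}u^2$, and a nonnegative potential that converges pointwise. Fatou's lemma then gives the lower bound in Mosco convergence. So the resolvents converge in norm. The lowest eigenvalues converge, and the ground states converge in $H^1$. Only boundedly many $n$ can have energy below a given level, by comparison with free fermions.

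The finite-dimensional distributions of the ground state diffusions therefore converge. By \eqref{eqn:LZ}, so do their laws. Choosing $M=M(L)$ large enough preserves (H3). It also transfers Theorems \ref{thm:mr} and \ref{thm:drift} to the original model.

\medskip\noindent{\bf The identities of Lemma \ref{lem:lax}.}
Let $H^0=-\beta^{-1}\Delta+g\sum_{i<j}x_{ij}^{-2}+\alpha|x|^2$, and let $\E^0$ be the form of $H^0+\A$. By \eqref{eqn:hardy}, $\E^0$ is equivalent to the squared norm of $\D^N$. By (H4), $K=H^0+\mathcal V$ with $\mathcal V$ bounded. So $K$ and $H^0$ have the same operator domain.

Consider the functions
\[
u=\prod_{i<j}x_{ij}^{\beta/2}\,e^{-\sqrt{\alpha\beta}|x|^2/2}\,p(x),
\]
with $p$ a symmetric polynomial. They are dense in $L^2$, and those with $\deg p\le k$ form a finite-dimensional invariant subspace of $H^0$. So they form an operator core. Since $\beta>1$, both $xu$ and $Au$ lie in $\D^N$.

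Conjugation by $\prod x_{ij}^{\beta/2}$ turns $H^0-\alpha|x|^2$ into $-\L_0$, where $\L_0=\beta^{-1}\Delta+\sum_{i\ne j}x_{ij}^{-1}\del_i$. It turns $A$ into $\frac2\beta\nabla$. We have $\nabla\L_0=(\L_0-\A)\nabla$ and $(\A x)_i=\sum_{j\ne i}x_{ij}^{-1}$. Hence, for $v\in C_c^\infty$ and by density for $v\in\D^N$,
\[
\E^0(xu,v)=\br{H^0u,x\cdot v}-\br{Au,v},\qquad\E^0(Au,v)=\br{H^0u,A^*v}-\frac{4\alpha}\beta\br{xu,v}.
\]
The map $A^*:\D^N\to L^2$ is bounded, by \eqref{eqn:hardy}. Taking $v=xu$ and $v=Au$ bounds both vectors in $\D^N$ by $C\|H^0u\|$. So both identities extend to the operator domain, which contains $\tp$.

It remains to add $\mathcal V$. The first identity of Lemma \ref{lem:lax} is immediate. For the second, note that on $\{|x_i|<R_L\}$ the function $\alpha|x|^2+\mathcal V$ is affine in $x_i$, with slope $\beta/4$. One integration by parts gives $\E(A\tp,v)=\br{K\tp,A^*v}-\frac12\br{\tp\1,v}$. Since $K\tp\in\D$, this is the claim. \qed

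\end{document}
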